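\documentclass[12pt, letterpaper]{amsart}
\usepackage{amssymb,amsfonts,geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\scat}{\operatorname{scat}}
\newcommand{\capa}{\operatorname{cap}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[2D NLS from 3D dynamics at every rate of confinement]{The 2D Cubic Nonlinear Schr\"odinger Equation from 3D Quantum Many-Body Dynamics at Every Rate of Confinement}
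\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons in $\R^3$, confined in one direction by a harmonic trap of frequency $\omega$. Assuming only initial condensation and bounded energy per particle, we derive the 2D cubic NLS for every scaling exponent $0<\beta\leq 1$, with no restriction on the relative growth of $N$ and $\omega$, and we compute the coupling constant in each regime. For $\beta<1$ this proves a conjecture of Chen and Holmer and determines the limit at and beyond their threshold. For $\beta=1$ hard cores are allowed, and we obtain the coupling constant of Schnee and Yngvason, including its logarithmic term. The proof tests the $N$-body equation against the survival probability of a killed diffusion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Bose--Einstein condensate held in a thin layer is expected to move according to the 2D cubic nonlinear Schr\"odinger equation (NLS)
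\begin{equation}\label{E:NLS}
i\partial_t\phi=-\Delta_x\phi+g|\phi|^2\phi\quad\text{in }\R^{2+1}.
\end{equation}
The particles themselves live in three dimensions and obey a linear equation. Write $r=(x,z)\in\R^{2+1}$ for the position of a particle. An $N$-body wave function $\psi_N$ has the marginal densities
\[
\gamma_N^{(k)}(\mathbf r_k;\mathbf r_k')=\int\psi_N(\mathbf r_k,\mathbf r_{N-k})\overline{\psi_N}(\mathbf r_k',\mathbf r_{N-k})\,d\mathbf r_{N-k},
\]
and condensation means that these approach tensor powers of a rank one projection. To justify \eqref{E:NLS} one has to show that condensation persists in time, and to find $g$. As in Chen and Holmer \cite{CH}, we separate the two stages of an experiment.

\medskip\noindent\textbf{Step A.} The gas is cooled to its ground state in a trap that is much tighter in $z$ than in $x$. Schnee and Yngvason \cite{SY} analyzed this state for repulsive radial interactions of finite range, hard cores included. Let $\omega$ be the frequency of the trap in $z$, let $a\ll\omega^{-1/2}$ be the scattering length, and put $h(z)=\pi^{-1/4}e^{-z^2/2}$, so that $\int h^4=(2\pi)^{-1/2}$. They found condensation in the minimizer of a 2D Gross--Pitaevskii (GP) functional when $Ng_{\rm SY}$ is of order one. The coupling constant, in the normalization of \eqref{E:NLS}, is $8\pi Ng_{\rm SY}$, where
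\begin{equation}\label{E:SY}
g_{\rm SY}=\Big|\log\frac{\omega}{\bar\rho}+\frac1{a\sqrt\omega\int h^4}\Big|^{-1}
\end{equation}
and $\bar\rho\sim N$ is the mean density. The logarithm is negligible in their Region I, and is not negligible in their Region II.

\medskip\noindent\textbf{Step B.} The trap in $x$ is removed, and the gas evolves under
\[
H_{N,\omega}=\sum_{j=1}^N(-\Delta_{r_j}+\omega^2z_j^2)+\sum_{i<j}a^{1-3\beta}V\Big(\frac{r_i-r_j}{a^\beta}\Big),\qquad 0<\beta\leq1.
\]
This stage is our subject. The choice made in \cite{CH} is $a=(N\sqrt\omega)^{-1}$.

\medskip
Replacing $z_j$ by $z_j/\sqrt\omega$ turns $H_{N,\omega}$ into
\begin{equation}\label{E:Htilde}
\tilde H_{N,\omega}=\sum_{j=1}^N\big(-\Delta_{x_j}+\omega(-\partial_{z_j}^2+z_j^2)\big)+\sum_{i<j}v(r_i-r_j),
\end{equation}
where
\begin{equation}\label{E:v}
v(x,z)=a^{1-3\beta}V\Big(\frac x{a^\beta},\frac z{a^\beta\sqrt\omega}\Big).
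\end{equation}
All pair potentials in this paper are measurable and even, with values in $[0,\infty]$. The operator \eqref{E:Htilde} is defined by its closed quadratic form, and acts in the closure of the form domain in the bosonic space $L^2_s(\R^{3N})$. Limits are taken along an arbitrary sequence on which $N\to\infty$ and $\omega\to\infty$. The quantities $a$ and $v$ vary along the sequence, whose index we omit.

Let $\tilde\gamma^{(k)}_{N,\omega}(t)$ be the marginal densities of $\tilde\psi_{N,\omega}(t)=e^{-it\tilde H_{N,\omega}}\tilde\psi_{N,\omega}(0)$. Our assumptions on the initial data are those of \cite[Theorem 1.1]{CH}:
\begin{enumerate}
\item[(a)] $\tilde\psi_{N,\omega}(0)\in L_s^2(\R^{3N})$ has norm one;
\item[(b)] $\tr\big|\tilde\gamma^{(1)}_{N,\omega}(0)-|\phi_0\otimes h\ra\la\phi_0\otimes h|\big|\to0$ for some $\phi_0\in H^1(\R^2)$;
\item[(c)] $\la\tilde\psi_{N,\omega}(0),(\tilde H_{N,\omega}-N\omega)\tilde\psi_{N,\omega}(0)\ra\leq C_0N$, in the sense of forms.
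\end{enumerate}
We say that \emph{the dynamics converges to the 2D cubic NLS with coupling constant $g$} if, for all data satisfying (a), (b), (c), all $k\geq1$ and all $T>0$,
\begin{equation}\label{E:conv}
\sup_{0\leq t\leq T}\tr\Big|\tilde\gamma^{(k)}_{N,\omega}(t)-|\phi(t)\otimes h\ra\la\phi(t)\otimes h|^{\otimes k}\Big|\longrightarrow0,
\end{equation}
where $\phi$ solves \eqref{E:NLS} with $\phi(0)=\phi_0$.

\begin{theorem}[main theorem, $\beta<1$]\label{T:soft}
Let $0<\beta<1$, $V\in L^1(\R^3)$ and $a=(N\sqrt\omega)^{-1}$. Suppose that
\[
\big(\omega^{\frac{1-\beta}{2\beta}}/N\big)^\beta\longrightarrow\sigma\in[0,\infty].
\]
Then the dynamics converges to the 2D cubic NLS with coupling constant
\[
g=\Big(\int h^4\Big)\int_{\R^3}V(x,z)\,e^{-\sigma^2z^2/2}\,dx\,dz,
\]
which is read as $0$ when $\sigma=\infty$.
\end{theorem}

The number $\sigma$ is the limiting ratio of the range $a^\beta$ of the interaction to the thickness $\omega^{-1/2}$ of the layer. For $\beta=1$ we need the scattering length, defined by
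\[
8\pi\scat(V)=\inf_{u\in\dot H^1(\R^3;\R)}\int_{\R^3}\big(2|\nabla u|^2+V(1-u)^2\big)\,dr .
\]

\begin{theorem}[main theorem, $\beta=1$]\label{T:GP}
Let $\beta=1$, and let $V$ be nonzero, with the value $+\infty$ permitted. Assume one of the following:
\begin{enumerate}
\item[(i)] $V$ has compact support and $a\sqrt\omega$ is bounded;
\item[(ii)] $V$ is integrable outside a ball and $Na\sqrt\omega$ is bounded.
\end{enumerate}
If
\begin{equation}\label{E:g}
8\pi N\Big(\log\omega+\frac1{a\sqrt\omega\,\scat(V)\int h^4}\Big)^{-1}\longrightarrow g<\infty,
\end{equation}
then the dynamics converges to the 2D cubic NLS with coupling constant $g$.
\end{theorem}

Both results are cases of a theorem in which $v$ has no prescribed form. Let $dm_*=(2\pi)^{-1/2}e^{-z^2/2}\,dx\,dz$, and define the capacity
\begin{equation}\label{E:cap}
\capa(v)=\inf_{u\in H^1(m_*;\R)}\int\big(2|\nabla_xu|^2+2\omega|\partial_zu|^2+u^2+v(1-u)^2\big)\,dm_* .
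\end{equation}

\begin{theorem}\label{T:general}
Suppose that the potentials $v$ in \eqref{E:Htilde} satisfy
\begin{enumerate}
\item[(V1)] $N\capa(v)\to g<\infty$;
\item[(V2)] $N\int_{|x|>\delta}v\,dm_*\to0$ for every $\delta>0$;
\item[(V3)] $\limsup N\int_{|z|>z_0}v\,dx\,dz<\infty$ for some $z_0$.
\end{enumerate}
Then the dynamics converges to the 2D cubic NLS with coupling constant $g$.
\end{theorem}

The body of the paper proves Theorem \ref{T:general}. Theorems \ref{T:soft} and \ref{T:GP} are deduced from it in Appendix \ref{A:deduce}.

We now compare these statements with earlier work. Chen and Holmer \cite{CH} obtained $g=\int V\int h^4$ for Schwartz $V$, $\beta<2/5$ and $N\geq\omega^{s(\beta)+\varepsilon}$, where $s(\beta)$ is the maximum of $\frac{1-\beta}{2\beta}$ and three other rational functions. In the caption of their Figure 1 they conjectured that the result holds for all $\beta<1$ with $s(\beta)=\frac{1-\beta}{2\beta}$. The case $\sigma=0$ of Theorem \ref{T:soft} proves this, and removes the $\varepsilon$. The other cases show that, for $V\neq0$, the condition $N\gg\omega^{\frac{1-\beta}{2\beta}}$ is necessary for that value of $g$.

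The closest later result is due to Bo{\ss}mann \cite{Bo}. It reaches all $\beta\in(0,1]$, for $a=(N\sqrt\omega)^{-1}$, in the windows
\begin{align*}
\omega^{\frac{1-\beta}{2\beta}}\ll N\ll\omega^{s}&\quad\text{for some }s<\tfrac{3-\beta}{2\beta},&&\text{if }\beta<1,\\
\omega^{s}\ll N\ll\omega&\quad\text{for some }s>0,&&\text{if }\beta=1.
\end{align*}
It requires $V$ to be bounded, radial and compactly supported, $\phi_0$ to be in $H^4$, and the energy per particle to converge to the NLS energy of $\phi_0$. We need none of these restrictions. The free evolution at $\sigma=\infty$ was predicted in \cite{Bo}, following a result for waveguides in \cite{KT}. On the other hand, \cite{Bo} admits more general confining potentials and an external field, which we do not consider.

Theorem \ref{T:GP} is the time-dependent counterpart of the condensation theorem of \cite{SY}, in both of their regions. Indeed, when $\scat(V)=1$ the constant in \eqref{E:g} is $\lim8\pi Ng_{\rm SY}$, because $\log\bar\rho=o(N)$. For $a=(N\sqrt\omega)^{-1}$ and $N^{-1}\log\omega\to\Lambda\in[0,\infty]$ it becomes
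\[
g=8\pi\Big(\Lambda+\frac1{\scat(V)\int h^4}\Big)^{-1}.
\]
Thus the usual GP constant $8\pi\scat(V)\int h^4$ is correct exactly when $\log\omega=o(N)$. We know of no earlier derivation of \eqref{E:NLS} from the 3D dynamics in Region II, or for hard spheres. Ground states from Step A provide data satisfying (a)--(c), by \cite[Theorems 1.1 and 1.3]{SY}. When $V\in L^1$ and $a=(N\sqrt\omega)^{-1}$, so do the products $(\phi_0\otimes h)^{\otimes N}$.

Our starting point is the BBGKY hierarchy, which for bounded $v$ reads
\begin{equation}\label{E:BBGKY}
\begin{aligned}
i\partial_t\tilde\gamma^{(k)}_{N,\omega}={}&\sum_{j\leq k}\big[-\Delta_{x_j}+\omega(-\partial_{z_j}^2+z_j^2),\tilde\gamma^{(k)}_{N,\omega}\big]+\sum_{i<j\leq k}\big[v(r_i-r_j),\tilde\gamma^{(k)}_{N,\omega}\big]\\
&+(N-k)\sum_{j\leq k}\tr_{k+1}\big[v(r_j-r_{k+1}),\tilde\gamma^{(k+1)}_{N,\omega}\big].
\end{aligned}
\end{equation}
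The scheme of compactness, convergence and uniqueness for such hierarchies was carried out in 3D by Erd\H os, Schlein and Yau \cite{ESY1,ESY2,ESY3}. Klainerman and Machedon \cite{KM} gave another approach to uniqueness, which Kirkpatrick, Schlein and Staffilani \cite{KSS} used in 2D. Other derivations of the GP equation rest on counting excited particles \cite{Pickl,JLP}, the method used in \cite{Bo}, or on Bogoliubov transformations \cite{BDS,BS}.

In \cite{CH}, the collision term in \eqref{E:BBGKY} is controlled through powers of the Hamiltonian. This is the source of the restriction $\beta<2/5$ and of the three extra exponents. We use only the expectation of the Hamiltonian, and this creates two difficulties.

First, the energy says too little about $\tilde\gamma^{(k+1)}_{N,\omega}$ on the support of $v$ to identify the collision term. We therefore multiply the test function by an exact solution $F$ of an auxiliary $N$-body elliptic equation. This replaces all interactions of the first $k$ particles by the bounded function $\lambda(1-F)$, where $\lambda$ is a parameter at our disposal. The device is modeled on the oscillating test functions for perforated domains of Cioranescu and Murat \cite{CM} and of Dal Maso and Garroni \cite{DG}. Its probabilistic side is familiar from Kac \cite{Kac}. The additional point here is that the obstacles are particles too, so we need pointwise bounds on the derivatives of $F$ in their positions.

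Second, the limit is only known to satisfy $\tr(-\Delta)\gamma^{(1)}\leq C_0$, while the uniqueness theorem used in \cite{CH} requires bounds for every $k$. We use the quantum de Finetti theorem, as in \cite{CHPS,ALR}, and apply a logarithmic functional in the manner of Crippa and De Lellis \cite{CDL} to Pickl's measure of depletion \cite{Pickl}.

\section{Outline of the proof of Theorem \ref{T:general}}\label{S:outline}

We first remove the transverse ground state by writing $\tilde\psi_{N,\omega}=e^{-iN\omega t}\psi\prod_jh(z_j)$. Put
\[
dm=h(z)^2\,dx\,dz,\qquad D=(\nabla_x,\sqrt\omega\,\partial_z),\qquad \cL_j=D_j^*D_j=-\Delta_{x_j}+\omega(-\partial_{z_j}^2+2z_j\partial_{z_j}).
\]
Then $\psi(t)$ is a symmetric unit vector in $L^2(m^N)$, and $\psi(t)=e^{-it\cH}\psi(0)$ with
\[
\cH=\cL+\sum_{i<j}v(r_i-r_j),\qquad\cL=\sum_{j=1}^N\cL_j .
\]
We write $\gamma_N^{(k)}$ for the marginal densities of $\psi$, as operators on $L^2(m^k)$. Unmarked norms are $L^2$ norms for these measures, and inner products are antilinear in the first argument. We identify $L^2(\R^2)$ with the $z$-independent functions in $L^2(m)$, and denote the projection onto them by $P_0$. If $z_1,z_2$ are independent with density $h^2$, then $z_1-z_2$ is a standard Gaussian. This explains the measure $m_*$.

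Functions of a relative position need not decay in $z$, so we measure them in the translation invariant norms
\[
[q]_p=\sup_{y\in\R}\|q\|_{L^p(\R^2\times[y,y+1],\,dx\,dz)} .
\]
For even $q$ and a pair $A=\{i,j\}$ we write $q_A=q_{ij}=q(r_i-r_j)$.

Fix $T>0$. Our test functions belong to
\[
\cT=C([0,T];H^3(\R^2))\cap C^1([0,T];L^2(\R^2)),
\]
so that they and their gradients are bounded. A constant $C$ may depend on $k$, $T$, $C_0$, the test function and the bounds in (V1), (V3). It never depends on $N$, $\omega$, $t$ or $\lambda$. We discard finitely many terms of the sequence whenever convenient.

A family of trace class operators $\{\gamma^{(k)}(t)\}_{k\geq1}$ is a \emph{limit point} if, along a subsequence,
\begin{equation}\label{E:topology}
\sup_{0\leq t\leq T}\big|\tr J\big(\gamma^{(k)}_N(t)-\gamma^{(k)}(t)\big)\big|\to0\quad\text{for all $k$ and all compact $J$ on }L^2(m^k).
\end{equation}
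The proof has five steps.

\medskip\noindent\textbf{Step I} (Energy and corrector estimates). Section \ref{S:energy} reduces the problem to bounded $v$ and records the bound $\|D_1\psi\|^2\leq C_0$. Section \ref{S:corrector} constructs $F$ and compares it pointwise with two-body functions.

\medskip\noindent\textbf{Step II} (Compactness of BBGKY). Proposition \ref{P:approx} shows that, up to an error $O(\lambda^{-1/6})$, the marginals satisfy a hierarchy with a fixed interaction of range $\lambda^{-1/2}$. It follows that every subsequence has a limit point (Theorem \ref{T:compact}). Each limit point is represented by probability measures $\mu_t$ on the unit ball of $L^2(\R^2)$.

\medskip\noindent\textbf{Step III} (Limit points satisfy GP). We let $N,\omega\to\infty$ and afterwards $\lambda\to\infty$. Theorem \ref{T:hierarchy} identifies the result as the 2D GP hierarchy with coupling constant $g$.

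\medskip\noindent\textbf{Step IV} (Uniqueness). By (b), $\la\phi_0,\gamma^{(1)}(0)\phi_0\ra=1$. Theorem \ref{T:unique} then gives $\gamma^{(k)}(t)=|\phi(t)\ra\la\phi(t)|^{\otimes k}$. Hence \eqref{E:topology} holds along the whole sequence with this limit.

\medskip\noindent\textbf{Step V} (Convergence in trace norm). The projections $|\phi(t)\ra\la\phi(t)|$, $0\leq t\leq T$, form a norm compact set. Therefore Step IV gives $\la\phi(t),\gamma_N^{(1)}(t)\phi(t)\ra\to1$ uniformly in $t$. The standard inequalities
\[
\tr\big|\gamma_N^{(k)}-|\phi\ra\la\phi|^{\otimes k}\big|\leq2\big(1-\la\phi^{\otimes k},\gamma^{(k)}_N\phi^{\otimes k}\ra\big)^{1/2}\leq2\sqrt k\,\big(1-\la\phi,\gamma_N^{(1)}\phi\ra\big)^{1/2}
\]
now yield \eqref{E:conv}.

\section{Energy estimate}\label{S:energy}

None of our estimates will involve the size of $v$. This allows the following reduction.

\begin{lemma}\label{L:reduce}
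It suffices to prove Theorem \ref{T:general} when each $v$ is bounded and compactly supported, and $\psi(0)$ is in the operator domain of $\cH$.
\end{lemma}

\begin{proof}
Fix $N,\omega$. Let $v_L=\min(v,L)\mathbf 1_{|r|\leq L}$, and let $\cH_L$ be the corresponding Hamiltonian. Its form increases to that of $\cH$. By the monotone convergence theorem for closed forms \cite{Simon}, $(1+\cH_L)^{-1}\to(1+\cH)^{-1}$ strongly, where the limit is extended by zero off the closure of the form domain. By polynomial approximation, $e^{-it\cH_L}(1+\cH_L)^{-1}$ also converges strongly, uniformly for $t\in[0,T]$. Hence $e^{-it\cH_L}\psi(0)\to e^{-it\cH}\psi(0)$ uniformly on $[0,T]$, first for $\psi(0)$ in the domain of $\cH$ and then in its closure.

Also $\capa(v_L)\uparrow\capa(v)$. Indeed, the minimizers for $v_L$ are bounded in $H^1(m_*)$, so a subsequence converges weakly and almost everywhere, and lower semicontinuity and Fatou's lemma apply.

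Choose $L$ so large that the two evolutions differ by at most $1/N$ and the two capacities by at most $1/N^2$. Replacing $v$ by $v_L$ preserves (V1)--(V3) and (a)--(c), and does not affect \eqref{E:conv}. Finally, replace $\psi(0)$ by the normalization of $\mathbf 1(\cH_L\leq L')\psi(0)$. This does not increase the energy, and changes $\psi(0)$ by at most $1/N$ if $L'$ is large.
\end{proof}

We make these assumptions in Sections \ref{S:energy}--\ref{S:limit}.

\begin{theorem}\label{T:energy}
For all $t$ and $j$,
\begin{equation}\label{E:energy}
\|D_j\psi(t)\|^2\leq C_0,\qquad\|(1-P_0^j)\psi(t)\|^2\leq\frac{C_0}{2\omega},
\end{equation}
where $P_0^j$ is $P_0$ acting on the $j$th particle.
\end{theorem}

\begin{proof}
By symmetry, $v\geq0$ and conservation of energy, $N\|D_j\psi\|^2\leq\la\psi,\cH\psi\ra\leq C_0N$. The second bound follows from the spectral gap $\cL_j\geq2\omega(1-P_0^j)$.
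\end{proof}

\section{Corrector estimates}\label{S:corrector}

Throughout this section $1\leq\lambda\leq\min(N,\omega)$. For a bounded function $\cU\geq0$ on $\R^{3N}$, let
\[
G_{\cU}=\int_0^\infty e^{-\lambda t}e^{-t(\cL+\cU)}\,dt,
\]
acting on bounded functions. Its basic properties are listed in Lemma \ref{L:resolvent}.

We begin with two particles. On functions of $r_1-r_2$, the operator $\cL_1+\cL_2$ acts as
\[
\cL_*=-2\Delta_x+2\omega(-\partial_z^2+z\partial_z),
\]
which is self-adjoint on $L^2(m_*)$. Define
\[
w=(\lambda+\cL_*+v)^{-1}v,\qquad f=1-w,\qquad\nu=vf .
\]
These functions are even. Moreover $f_A=\lambda G_{v_A}1$, so $0\leq w\leq1$, and
\begin{equation}\label{E:twobody}
(\cL_*+v)f=\lambda w,\qquad w=\int_0^\infty e^{-\lambda t}K^2_t\nu\,dt .
\end{equation}
Here $K_t^2=e^{-t\cL_*}$ is one of the two Gaussian operators $K^2_t,K^3_t$ defined in \eqref{E:K}. With $C_1$ the constant in \eqref{E:gradkernel}, we also set
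\[
\Gamma=C_1\int_0^\infty e^{-\lambda t}t^{-1/2}K_t^3\nu\,dt .
\]
Finally, let $\kappa_\lambda$ be the convolution kernel of $\lambda(\lambda-2\Delta)^{-1}$ on $\R^2$. It is a probability density, with $\|\kappa_\lambda\|_{L^p}=C_p\lambda^{1-1/p}$ for $p<\infty$.

\begin{lemma}\label{L:twobody}
We have
\begin{equation}\label{E:wbounds}
[w]_p\leq\frac CN\lambda^{-1/p}\quad(1\leq p\leq2),\qquad[\Gamma]_p\leq\frac CN\lambda^{\frac12-\frac1p}\quad(1\leq p\leq\tfrac65).
\end{equation}
For each fixed $\lambda$, $N\lambda w\to g\kappa_\lambda(x)$ in $L^2(m_*)$.
\end{lemma}

\begin{proof}
Integrate \eqref{E:Kbound} in time. The singularities at $t=0$ are integrable in the stated ranges of $p$, and $\lambda\leq\omega$. We get
\begin{equation}\label{E:wnu}
[w]_p\leq C\|\nu\|_{L^1(dr)}\lambda^{-1/p},\qquad[\Gamma]_p\leq C\|\nu\|_{L^1(dr)}\lambda^{\frac12-\frac1p}.
\end{equation}
Since $0\leq\nu\leq v$, condition (V3) gives
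\begin{equation}\label{E:numass}
\|\nu\|_{L^1(dr)}\leq C\int\nu\,dm_*+\frac CN .
\end{equation}
We indicate the dependence on $\lambda$ by a subscript for a moment. The function $w_1$ is the minimizer in \eqref{E:cap}, and its equation shows that $\capa(v)=\int\nu_1\,dm_*$. By (V1), \eqref{E:numass}, \eqref{E:wnu} and \eqref{E:S0}, $\|w_1\|_{L^2(m_*)}\leq C/N$. Pair the equation for $w_\lambda$ with $w_1$, pair the equation for $w_1$ with $w_\lambda$, and subtract. As $0\leq w_\lambda\leq w_1$, this gives
\begin{equation}\label{E:masses}
0\leq\int\nu_\lambda\,dm_*-\capa(v)=(\lambda-1)\int w_\lambda w_1\,dm_*\leq\frac{C\lambda}{N^2}.
\end{equation}
Hence $\|\nu_\lambda\|_{L^1(dr)}\leq C/N$, which proves \eqref{E:wbounds}.

Now fix $\lambda$, and let a bar denote the average in $z$ against the standard Gaussian. By \eqref{E:masses}, (V1) and (V2), the functions $N\bar\nu\geq0$ have integral tending to $g$ and concentrate at $x=0$. Thus $N\lambda\bar w=\kappa_\lambda*N\bar\nu\to g\kappa_\lambda$ in $L^2(\R^2)$. On functions with vanishing average, $\cL_*\geq2\omega$. Writing $K_t^2=K^2_{t/2}K^2_{t/2}$ and using \eqref{E:Kbound} and \eqref{E:S0}, we find
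\[
N\|w-\bar w\|_{L^2(m_*)}\leq C\int_0^\infty e^{-\omega t}t^{-1/2}\big(1+(\omega t)^{-1/4}\big)\,dt\leq C\omega^{-1/2}.\qedhere
\]
\end{proof}

We turn to $N$ particles. Fix $k$, and call the indices $1,\dots,k$ \emph{tagged}. Let $\cP$ be the set of pairs $\{i,j\}$ that contain a tagged index, so $|\cP|\leq kN$. Sums over $A$ and $B$ below run over $\cP$. Put
\[
\cV=\sum_Av_A,\qquad W=\sum_Aw_A,\qquad F=\lambda G_{\cV}1 .
\]
Then $0\leq F\leq1$, and
\begin{equation}\label{E:F}
(\cL+\cV)F=\lambda(1-F).
\end{equation}
In probabilistic terms, $F$ is the probability that the diffusion generated by $-\cL$, killed at rate $\cV$, survives to an independent exponential time of mean $1/\lambda$.

\begin{theorem}\label{T:corrector}
Let $E=W-(1-F)$ and $\cM=\sum_{A\neq B}(\lambda w_Aw_B+\Gamma_A\Gamma_B)$, where the sum is over ordered pairs $(A,B)$. Then, pointwise,
\begin{gather}
0\leq E\leq W,\label{E:F1}\\
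|D_lF|\leq\sum_{A\ni l}\Gamma_A\qquad(1\leq l\leq N),\label{E:F2}\\
\lambda E\leq\cM+\lambda G_0\cM.\label{E:F3}
\end{gather}
\end{theorem}

\begin{proof}
Since $\cV\geq v_A$, we have $F\leq f_A$, and hence
\begin{equation}\label{E:vF}
0\leq v_AF\leq\nu_A .
\end{equation}
The resolvent identity gives $1-F=G_0(\cV F)\leq\sum_AG_0\nu_A=W$. This is \eqref{E:F1}.

For \eqref{E:F2}, let $\cV'=\sum_{A\not\ni l}v_A$. The function $\lambda G_{\cV'}1$ does not depend on $r_l$, and
\[
\lambda G_{\cV'}1-F=\sum_{A\ni l}\int_0^\infty e^{-\lambda t}e^{-t(\cL+\cV')}(v_AF)\,dt .
\]
The kernel of $e^{-t(\cL+\cV')}$ is a product. One factor is the free kernel $S_t(r_l,r_l')$ of \eqref{E:Mehler}. The other involves only the remaining particles, and lies between zero and their free kernel. The derivative $D_l$ falls on the first factor, where we use \eqref{E:gradkernel}. By \eqref{E:vF}, the term $A=\{l,j\}$ contributes at most
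\[
C_1\int_0^\infty e^{-\lambda t}t^{-1/2}\iint p_{2t}(x_l-x_l')\,n_s(z_l'-\theta z_l)\,S_t(r_j,r_j')\,\nu(r_l'-r_j')\,dr_l'\,dr_j'\,dt,
\]
in the notation of \eqref{E:Mehler}. Variances add, so the double integral equals $K^3_t\nu(r_l-r_j)$. This proves \eqref{E:F2}. The same argument with a single pair gives $|D_lf_A|\leq\Gamma_A$.

For \eqref{E:F3}, we compare $F$ with $\Pi=\prod_Af_A$. Let $\Pi_A$ and $\Pi_{AB}$ be this product with the indicated factors omitted. By \eqref{E:twobody}, \eqref{E:F} and the product rule,
\begin{equation}\label{E:FPi}
(\lambda+\cL+\cV)(F-\Pi)=\lambda\Big(1-\Pi-\sum_Aw_A\Pi_A\Big)+\sum_{A\neq B}\Pi_{AB}\sum_lD_lf_A\cdot D_lf_B .
\end{equation}
Consider independent events with probabilities $w_A$. The bracket in \eqref{E:FPi} is the probability that at least two of them occur, so it is at most $\sum_{A\neq B}w_Aw_B$. Two distinct pairs share at most one index. Therefore the right side of \eqref{E:FPi} is at most $\cM$, and
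\[
F-\Pi\leq G_{\cV}\cM\leq G_0\cM .
\]
Bonferroni's inequality gives $\Pi-1+W\leq\sum_{A\neq B}w_Aw_B\leq\cM/\lambda$. Adding the last two bounds proves \eqref{E:F3}.
\end{proof}

\begin{corollary}\label{C:error}
Let $\varphi\in L^2\cap L^\infty(\R^2)$ and $\Phi=\varphi^{\otimes k}$. Let $\Psi=\Psi(r_{k+1},\dots,r_N)$ satisfy $\|\Psi\|+\max_j\|D_j\Psi\|\leq C_2$. Then
\[
\lambda\int E\,|\Phi\Psi|^2\,dm^N\leq C\lambda^{-2/3},
\]
where $C$ depends on $\varphi$ and $\Psi$ only through upper bounds for $\|\varphi\|$, $\|\varphi\|_\infty$ and $C_2$.
\end{corollary}

\begin{proof}
We first show that
\begin{equation}\label{E:Mbound}
\int\cM\,|\Phi\Psi|^2\,dm^N\leq C\lambda^{-2/3}.
\end{equation}
Let $q$ be $\sqrt\lambda\,w$ or $\Gamma$. In both cases \eqref{E:wbounds} gives $[q]_1\leq CN^{-1}\lambda^{-1/2}$ and $[q]_{6/5}\leq CN^{-1}\lambda^{-1/3}$. Let $A\neq B$.

Suppose one of the two pairs, say $A$, contains a tagged index $i\notin B$. Integrate first in $r_i$, and then in a tagged variable of $B$. By \eqref{E:S0}, $\int q_Aq_B|\Phi\Psi|^2\leq C[q]_1^2$.

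Otherwise $A=\{i,j\}$ and $B=\{i,l\}$, with $i\leq k$ and distinct $j,l>k$. Integrate in the tagged variables, and then apply \eqref{E:S3} and \eqref{E:S1} in $r_l$. This gives $\int q_Aq_B|\Phi\Psi|^2\leq C[q]_{6/5}^2$.

There are at most $(kN)^2$ choices of $(A,B)$, so \eqref{E:Mbound} follows.

The semigroup $e^{-t\cL}$ is symmetric with respect to $m^N$, and
\[
e^{-t\cL}|\Phi\Psi|^2=|\varphi_t^{\otimes k}\Psi_t|^2,\qquad\varphi_t=(e^{t\Delta}|\varphi|^2)^{1/2},\quad\Psi_t=(e^{-t\cL}|\Psi|^2)^{1/2}.
\]
Here $\|\varphi_t\|=\|\varphi\|$, $\|\varphi_t\|_\infty\leq\|\varphi\|_\infty$ and $\|\Psi_t\|=\|\Psi\|$. Formula \eqref{E:Mehler} shows that $|D_je^{-t\cL}u|\leq e^{-t\cL}|D_ju|$. Applying this to $u=|\Psi|^2$ and using Cauchy--Schwarz, we get $|D_j\Psi_t|^2\leq e^{-t\cL}|D_j\Psi|^2$, and so $\|D_j\Psi_t\|\leq\|D_j\Psi\|$. Thus \eqref{E:Mbound} applies to $\varphi_t,\Psi_t$ uniformly in $t$. Averaging against $\lambda e^{-\lambda t}dt$ shows that it also holds with $\lambda G_0\cM$ in place of $\cM$. We conclude by \eqref{E:F3}.
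\end{proof}

\section{Compactness of the BBGKY sequence}\label{S:compact}

\begin{theorem}\label{T:compact}
Every subsequence of $\{\gamma_N^{(k)}\}$ has a limit point in the sense of \eqref{E:topology}.
\end{theorem}

The proof is at the end of the section. We first describe the limit points, using the weak quantum de Finetti theorem \cite{AN,LNR}. It states the following. If the marginal densities of a sequence of bosonic $N$-body states over a separable Hilbert space converge weak* to $\gamma^{(k)}$ for every $k$, as $N\to\infty$, then there is a Borel probability measure $\mu$ on the closed unit ball with $\gamma^{(k)}=\int|u\ra\la u|^{\otimes k}\,d\mu(u)$ for all $k$.

\begin{corollary}\label{C:deFinetti}
For every limit point and every $t\in[0,T]$ there is a probability measure $\mu_t$ on the closed unit ball of $L^2(\R^2)$ such that
\begin{equation}\label{E:deFinetti}
\gamma^{(k)}(t)=\int|u\ra\la u|^{\otimes k}\,d\mu_t(u),\qquad\int\|\nabla u\|^2\,d\mu_t(u)\leq C_0 .
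\end{equation}
\end{corollary}

\begin{proof}
Apply the theorem in $L^2(m)$. By \eqref{E:energy} and weak* lower semicontinuity, $\tr(1-P_0)\gamma^{(1)}=0$ and $\tr(-\Delta_x)\gamma^{(1)}\leq C_0$. The first relation says that $u=P_0u$ for $\mu_t$-almost every $u$.
\end{proof}

The next proposition is our substitute for \eqref{E:BBGKY}. For $\varphi\in\cT$ set
\[
\Phi=\varphi^{\otimes k},\qquad\Xi=\Big(-i\partial_t-\sum_{j\leq k}\Delta_{x_j}\Big)\Phi,\qquad B_\lambda=\big(|\Phi\ra\la\Phi|\otimes1\big)\,\kappa_\lambda(x_1-x_{k+1}).
\]
Since $\varphi\in L^\infty$ and $\kappa_\lambda\in L^2$, the operator $B_\lambda$ is bounded on $L^2(m^{k+1})$, with norm at most $C\lambda^{1/2}$.

\begin{proposition}\label{P:approx}
For every fixed $\lambda\geq1$, and uniformly in $0\leq t_1\leq t_2\leq T$,
\begin{equation}\label{E:approx}
\bigg|\la\Phi,\gamma_N^{(k)}\Phi\ra\Big|_{t_1}^{t_2}-2\Im\int_{t_1}^{t_2}\Big(\la\Xi,\gamma_N^{(k)}\Phi\ra+kg\tr B_\lambda\gamma_N^{(k+1)}\Big)dt\bigg|\leq C\lambda^{-1/6}+o(1).
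\end{equation}
Here $o(1)\to0$ as $N,\omega\to\infty$ with $\lambda$ fixed.
\end{proposition}

\begin{proof}
Define two functions of $r_{k+1},\dots,r_N$ by
\[
\Psi=\int\overline\Phi\,F\psi\,dm^k,\qquad\Psi^0=\int\overline\Phi\,\psi\,dm^k .
\]
Then
\[
\|\Psi^0\|^2=\la\Phi,\gamma_N^{(k)}\Phi\ra,\qquad\la\Xi\Psi^0,\psi\ra=\la\Xi,\gamma_N^{(k)}\Phi\ra,\qquad\la(\kappa_\lambda)_{1,k+1}\Phi\Psi^0,\psi\ra=\tr B_\lambda\gamma_N^{(k+1)} .
\]
We will differentiate $\|\Psi\|^2$ and compare the result with these quantities.

\emph{Preliminary bounds.} Let $i\leq k$ and $j\neq i$, and let $\Theta$ be a function of $r_{k+1},\dots,r_N$. Then
\begin{equation}\label{E:basic}
\int|q(r_i-r_j)|\,\big(|\Phi|+|\nabla_{x_i}\Phi|\big)\,|\Theta|\,|\psi|\,dm^N\leq C[q]_{6/5}\|\Theta\| .
\end{equation}
To see this, bound $\varphi(x_i)$ and $\nabla\varphi(x_i)$ by their suprema, apply \eqref{E:S2} in $r_i$, and use Cauchy--Schwarz in the other variables together with \eqref{E:energy}.

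For $j>k$ we have $D_j\Psi=\int\overline\Phi\,(FD_j\psi+\psi D_jF)\,dm^k$. By \eqref{E:F2}, \eqref{E:basic} and duality,
\begin{equation}\label{E:PsiH1}
\|\Psi\|+\|D_j\Psi\|+\|\Psi^0\|+\|D_j\Psi^0\|\leq C .
\end{equation}
By \eqref{E:S1}, \eqref{E:energy} and \eqref{E:wbounds},
\begin{equation}\label{E:Wpsi}
\int W|\psi|^2\,dm^N\leq CN[w]_{3/2}\leq C\lambda^{-2/3}.
\end{equation}
Since $(1-F)^2\leq1-F\leq W$, it follows that
\begin{equation}\label{E:undress}
\|(1-F)\psi\|+\|\Psi-\Psi^0\|\leq C\lambda^{-1/3}.
\end{equation}

\emph{The time derivative.} Write $\cH=\sum_{i\leq k}\cL_i+\cV+\cH'$, where $\cH'$ is the Hamiltonian of the particles $k+1,\dots,N$. By Lemma \ref{L:resolvent}, multiplication by $F$ preserves the domain of $\cL$, which is also that of $\cH$. Hence $\Psi$ is in the domain of $\cH'$, and $F\Phi\Psi$ is in that of $\cH$. We have
\[
\frac d{dt}\|\Psi\|^2=2\Im\big\la-iF(\partial_t\Phi)\Psi+\cH(F\Phi\Psi),\psi\big\ra .
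\]
By \eqref{E:F} and the product rule, the first entry of this inner product equals
\[
F\Xi\Psi+\lambda(1-F)\Phi\Psi-2\sum_{i\leq k}(\nabla_{x_i}F\cdot\nabla_{x_i}\Phi)\Psi-2\sum_{j>k}\Phi\,D_jF\cdot D_j\Psi+F\Phi\,\cH'\Psi .
\]
The last term contributes $\la\cH'\Psi,\Psi\ra$, which is real. Since $1-F=W-E$, we arrive at
\begin{equation}\label{E:derivative}
\frac d{dt}\|\Psi\|^2=2\Im(\mathrm I-2\,\mathrm{II}-\mathrm{III}+\mathrm{IV}),
\end{equation}
where
\begin{gather*}
\mathrm I=\la\Xi\Psi,F\psi\ra,\qquad\mathrm{II}=\sum_{i\leq k}\la(\nabla_{x_i}F\cdot\nabla_{x_i}\Phi)\Psi,\psi\ra+\sum_{j>k}\la\Phi\,D_jF\cdot D_j\Psi,\psi\ra,\\
\mathrm{III}=\lambda\la E\Phi\Psi,\psi\ra,\qquad\mathrm{IV}=\lambda\la W\Phi\Psi,\psi\ra .
\end{gather*}

For I, \eqref{E:undress} gives $\mathrm I=\la\Xi\Psi^0,\psi\ra+O(\lambda^{-1/3})$.

For II, we insert \eqref{E:F2}. This produces at most $2kN$ integrals of the form \eqref{E:basic}, with $q=\Gamma$ and with $\Theta=\Psi$ or $\Theta=|D_j\Psi|$. By \eqref{E:PsiH1} and \eqref{E:wbounds},
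\[
|\mathrm{II}|\leq CN[\Gamma]_{6/5}\leq C\lambda^{-1/3}.
\]

For III, we use Cauchy--Schwarz, \eqref{E:F1}, \eqref{E:Wpsi} and Corollary \ref{C:error}:
\[
|\mathrm{III}|\leq\Big(\lambda\int W|\psi|^2\Big)^{1/2}\Big(\lambda\int E|\Phi\Psi|^2\Big)^{1/2}\leq C\lambda^{1/6}\lambda^{-1/3}=C\lambda^{-1/6}.
\]

For IV, note that $N\lambda[w]_{6/5}\leq C\lambda^{1/6}$. By \eqref{E:basic} and \eqref{E:undress}, replacing $\Psi$ by $\Psi^0$ costs at most $C\lambda^{-1/6}$. By symmetry, the $k(N-k)$ pairs with exactly one tagged index then give equal contributions. Each single pair contributes $O(\lambda^{1/6}/N)$. Therefore
\[
\mathrm{IV}=k\la N\lambda w_{1,k+1}\Phi\Psi^0,\psi\ra+O(\lambda^{-1/6})+o(1).
\]
Put $q=N\lambda w-g\kappa_\lambda$, so that $[q]_{6/5}\leq C\lambda^{1/6}$. Split $\Psi^0$ into $(1-P_0^{k+1})\Psi^0$ and $P_0^{k+1}\Psi^0$. The first part has norm at most $C\omega^{-1/2}$ by \eqref{E:energy}, and we apply \eqref{E:basic} to it. The second part does not depend on $z_{k+1}$. Integrating in $z_1$, $z_{k+1}$ and $x_1$ shows that $\|q_{1,k+1}\Phi P_0^{k+1}\Psi^0\|\leq C\|q\|_{L^2(m_*)}$. By Lemma \ref{L:twobody},
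\[
|\la q_{1,k+1}\Phi\Psi^0,\psi\ra|\leq C\lambda^{1/6}\omega^{-1/2}+C\|q\|_{L^2(m_*)}=o(1).
\]
Thus $\mathrm{IV}=kg\tr B_\lambda\gamma_N^{(k+1)}+O(\lambda^{-1/6})+o(1)$.

All these bounds are uniform in $t$. We integrate \eqref{E:derivative} and use \eqref{E:undress} at the endpoints to obtain \eqref{E:approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:compact}]
Let $\varphi\in H^3(\R^2)$ be independent of time, and let $J=|\Phi\ra\la\Phi|$. Proposition \ref{P:approx} gives
\[
\big|\tr J\big(\gamma_N^{(k)}(t_2)-\gamma_N^{(k)}(t_1)\big)\big|\leq C\lambda^{1/2}|t_2-t_1|+C\lambda^{-1/6}+o(1).
\]
Since $\lambda$ is arbitrary and each function $\tr J\gamma_N^{(k)}(\cdot)$ is continuous, these functions are equicontinuous.

The operators $J$ of this form span a dense subspace of the compact operators on $L^2_s(\R^{2k})$. Indeed, if a trace class operator $\gamma$ annihilates them all, then $\la\varphi^{\otimes k},\gamma\chi^{\otimes k}\ra=0$ for all $\varphi,\chi$ by polarization, and so $\gamma=0$. Let $P$ be the projection of $L^2(m^k)$ onto $L^2_s(\R^{2k})$. By \eqref{E:energy},
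\[
\tr|\gamma_N^{(k)}-P\gamma_N^{(k)}P|\leq2\big(\tr(1-P)\gamma_N^{(k)}\big)^{1/2}\leq C\omega^{-1/2}.
\]
Hence $\tr J\gamma_N^{(k)}(\cdot)$ is equicontinuous for every compact $J$ on $L^2(m^k)$. The compact operators form a separable space whose dual is the trace class. The Arzel\`a--Ascoli theorem and a diagonal argument finish the proof.
\end{proof}

\section{Limit points satisfy the GP hierarchy}\label{S:limit}

The 2D GP hierarchy with coupling constant $g$ is
\[
i\partial_t\gamma^{(k)}=\sum_{j\leq k}[-\Delta_{x_j},\gamma^{(k)}]+g\sum_{j\leq k}\tr_{k+1}[\delta(x_j-x_{k+1}),\gamma^{(k+1)}].
\]
For densities of the form \eqref{E:deFinetti}, testing it against $|\varphi\ra\la\varphi|^{\otimes k}$ gives equation \eqref{E:GPweak} below. This is the sense in which we understand the hierarchy.

\begin{theorem}\label{T:hierarchy}
Let $\mu_t$ represent a limit point, as in Corollary \ref{C:deFinetti}. Let $\varphi\in\cT$, and write $c=c(t,u)=\la\varphi(t),u\ra$. For all $k\geq1$ and $t\in[0,T]$,
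\begin{multline}\label{E:GPweak}
\int|c|^{2k}\,d\mu_t-\int|c|^{2k}\,d\mu_0\\
=2k\int_0^t\!\!\int|c|^{2k-2}\Im\Big(\bar c\,\big[\la(-i\partial_\tau-\Delta)\varphi,u\ra+g\la\varphi,|u|^2u\ra\big]\Big)\,d\mu_\tau\,d\tau .
\end{multline}
\end{theorem}

\begin{proof}
Fix $\lambda$, and pass to the limit in \eqref{E:approx} with $t_1=0$ and $t_2=t$. The terms containing $\gamma_N^{(k)}$ are tested against rank one operators, so they converge.

For the collision term, let $\Lambda_L=P_0\mathbf 1(|\nabla_x|\leq L)$ act on particle $k+1$. The operator $B_\lambda^*\Lambda_L$ has the kernel
\[
\kappa_\lambda(x_1-x_{k+1})\,\Phi(\mathbf x_k)\overline\Phi(\mathbf x_k')\,\chi_L(x_{k+1}-x_{k+1}')
\]
with $\chi_L\in L^2(\R^2)$. This kernel is square integrable, so $\Lambda_LB_\lambda$ is compact. By \eqref{E:energy},
\[
|\tr(1-\Lambda_L)B_\lambda\gamma_N^{(k+1)}|\leq C\lambda^{1/2}\big(\tr(1-\Lambda_L)\gamma_N^{(k+1)}\big)^{1/2}\leq C\lambda^{1/2}(L^{-1}+\omega^{-1/2}).
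\]
By \eqref{E:deFinetti}, the same bound holds for $\gamma^{(k+1)}$, without the term $\omega^{-1/2}$. Letting $L\to\infty$ last, we find for each $\tau$ that
\[
\tr B_\lambda\gamma_N^{(k+1)}\longrightarrow\tr B_\lambda\gamma^{(k+1)}=\int|c|^{2k-2}\,\bar c\,\la\varphi,(\kappa_\lambda*|u|^2)u\ra\,d\mu_\tau .
\]
The convergence is bounded. Hence \eqref{E:GPweak} holds up to an error $C\lambda^{-1/6}$ if $|u|^2$ is replaced by $\kappa_\lambda*|u|^2$.

For $u\in H^1(\R^2)$ with $\|u\|\leq1$,
\[
\big|\la\varphi,(\kappa_\lambda*|u|^2-|u|^2)u\ra\big|\leq\|\varphi\|_\infty\big\|\kappa_\lambda*|u|^2-|u|^2\big\| .
\]
The right side tends to zero as $\lambda\to\infty$, and it is at most $C\|u\|_{L^4}^2\leq C\|\nabla u\|$. By \eqref{E:deFinetti}, dominated convergence applies, first in $u$ and then in $\tau$. The inner integrals are measurable in $\tau$, being iterated pointwise limits of continuous functions.
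\end{proof}

\section{Uniqueness of the 2D GP hierarchy}\label{S:unique}

We use the following standard facts about \eqref{E:NLS} with $g\geq0$; see \cite{Caz}. The equation is globally well-posed in $H^1(\R^2)$, and mass and energy are conserved. The Strichartz norm $\|\phi\|_{L^4([0,T];W^{1,4})}$, and hence $\|\phi\|_{L^4([0,T];L^\infty)}$, is bounded in terms of $T$, $g$ and $\|\phi_0\|_{H^1}$. Data in $H^3$ give solutions in $\cT$.

\begin{theorem}\label{T:unique}
Let $\mu_t$, $0\leq t\leq T$, be probability measures on the closed unit ball of $L^2(\R^2)$ that satisfy $\int\|\nabla u\|^2d\mu_t\leq C_0$ and \eqref{E:GPweak}. Suppose that $\int|\la\phi_0,u\ra|^2d\mu_0=1$ for a unit vector $\phi_0\in H^1$. Then, for each $t$, $\mu_t$-almost every $u$ equals $\phi(t)$ up to a phase.
\end{theorem}

\begin{proof}
Let $\varphi$ solve \eqref{E:NLS} with normalized data in $H^3$. The square bracket in \eqref{E:GPweak} is then $g\la\varphi,(|u|^2-|\varphi|^2)u\ra$. Taking linear combinations over $k$, we get for every polynomial $\Theta$
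\begin{equation}\label{E:renorm}
\int\Theta(|c|^2)\,d\mu_t-\int\Theta(|c|^2)\,d\mu_0=2g\int_0^t\!\!\int\Theta'(|c|^2)\,Y\,d\mu_\tau\,d\tau,
\end{equation}
where $Y=\Im\big(\bar c\,\la\varphi,(|u|^2-|\varphi|^2)u\ra\big)$.

Write $u=c\varphi+\eta$ and $\alpha=1-|c|^2$. Then $\eta\perp\varphi$, so $\|\eta\|^2\leq\alpha\leq1$. We have
\[
Y=\Im\int(|u|^2-|\varphi|^2)\,\overline{c\varphi}\,\eta\,dx,\qquad|u|^2-|\varphi|^2=-\alpha|\varphi|^2+2\Re(\overline{c\varphi}\,\eta)+|\eta|^2 .
\]
The 2D Gagliardo--Nirenberg inequality $\|\eta\|_{L^3}^3\leq C\|\eta\|^2\|\nabla\eta\|$ gives
\begin{equation}\label{E:Y}
|Y|\leq C\alpha\Big(\|\varphi\|_\infty^2+\|\varphi\|_\infty\big(\|\nabla u\|+\|\nabla\varphi\|\big)\Big).
\end{equation}
In particular $\int|Y|\,d\mu_\tau$ is bounded in $\tau$, and \eqref{E:renorm} extends to all $\Theta\in C^1([0,1])$. For $\delta>0$ choose
\[
\Theta(y)=\log\Big(1+\frac{1-y}\delta\Big).
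\]
Then $|\Theta'(|c|^2)|=(\delta+\alpha)^{-1}$, which cancels the factor $\alpha$ in \eqref{E:Y}. By hypothesis, $\mu_0$-almost every $u$ equals $\phi_0$ up to a phase. Thus
\[
\int\Theta\big(|\la\varphi(t),u\ra|^2\big)\,d\mu_t\leq\Theta\big(|\la\varphi(0),\phi_0\ra|^2\big)+C_3,
\]
where $C_3$ depends only on $T$, $g$, $C_0$ and an upper bound for $\|\varphi(0)\|_{H^1}$. Let $\varphi(0)\to\phi_0$ in $H^1$. We obtain
\[
\int\log\Big(1+\frac{1-|\la\phi(t),u\ra|^2}\delta\Big)\,d\mu_t\leq C_3\qquad\text{for all }\delta>0 .
\]
Letting $\delta\to0$ shows that $|\la\phi(t),u\ra|=1$ for $\mu_t$-almost every $u$. Since $\|u\|\leq1=\|\phi(t)\|$, the claim follows.
\end{proof}

With Steps IV and V of Section \ref{S:outline}, this completes the proof of Theorem \ref{T:general}.

\section{Conclusion}

Under the assumptions (a)--(c), the 2D cubic NLS governs the confined dynamics, and its coupling constant is the limit of $N$ times a two-body capacity. For $a=(N\sqrt\omega)^{-1}$ and $0<\beta\leq1$, every sequence $N,\omega\to\infty$ has a subsequence covered by Theorem \ref{T:soft} or Theorem \ref{T:GP}, so all limits are identified. We have not obtained a rate of convergence. We have also not treated anharmonic confinement, hard cores much wider than the layer, or the Thomas--Fermi regime $g=\infty$.

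\appendix

\section{Basic operator facts and Sobolev-type lemmas}

Throughout, $\omega\geq1$.

\begin{lemma}\label{L:Sobolev}
Let $\|u\|_E^2=\|u\|_{L^2(m)}^2+\|Du\|_{L^2(m)}^2$. For $1\leq p<\infty$,
\begin{gather}
\|q\|_{L^p(m)}+\|q\|_{L^p(m_*)}\leq C[q]_p,\label{E:S0}\\
\int|q|\,|u|^2\,dm\leq C[q]_{3/2}\|u\|_E^2,\label{E:S1}\\
\int|q|\,|u|\,dm\leq C[q]_{6/5}\|u\|_E .\label{E:S2}
\end{gather}
If $Q(r,r')=\int|q(y-r)|\,|q(y-r')|\,dm(y)$, then
\begin{equation}\label{E:S3}
\sup_r\,[Q(r,\cdot)]_{3/2}\leq C[q]_{6/5}^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma_j=\R^2\times[j,j+1]$ for $j\in\mathbb Z$. The suprema of a Gaussian in $z$ over these slabs are summable, which gives \eqref{E:S0}. The identity
\[
\|\partial_z(uh)\|_{L^2(dr)}^2+\|zuh\|_{L^2(dr)}^2=\|\partial_zu\|_{L^2(m)}^2+\|u\|_{L^2(m)}^2
\]
shows that $\|uh\|_{H^1(\R^3)}^2\leq2\|u\|_E^2$. On each slab use H\"older's inequality and $\|uh\|_{L^6(\Sigma_j)}\leq C\|uh\|_{H^1(\Sigma_j)}$, and then sum over $j$. This proves \eqref{E:S1}. It also proves \eqref{E:S2}, where the spare factor $h$ makes the sum converge.

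For \eqref{E:S3}, restrict $y$ to $\Sigma_j$ and $r'$ to any slab of thickness one. Then $y-r'$ lies in a slab of thickness two. Young's inequality $L^{6/5}*L^{6/5}\subset L^{3/2}$ bounds this part by $C[q]_{6/5}^2\sup_{[j,j+1]}h^2$. Sum over $j$.
\end{proof}

Let $p_t(x)=(4\pi t)^{-1}e^{-|x|^2/4t}$, and let $n_s$ be the centered Gaussian density of variance $s$ on $\R$. By Mehler's formula, the kernel of $e^{-t\cL_1}$ with respect to Lebesgue measure is
\begin{equation}\label{E:Mehler}
S_t(r,r')=p_t(x-x')\,n_{s/2}(z'-\theta z),\qquad\theta=e^{-2\omega t},\quad s=1-\theta^2 .
\end{equation}
For $j=2,3$ define
\begin{equation}\label{E:K}
K_t^j\nu(x,z)=\int p_{jt}(x-x')\,n_{js/2}(z'-\theta z)\,\nu(x',z')\,dx'\,dz' .
\end{equation}
Then $K_t^2=e^{-t\cL_*}$.

\begin{lemma}\label{L:kernel}
There is an absolute constant $C_1$ such that
\begin{equation}\label{E:gradkernel}
|D_rS_t(r,r')|\leq C_1t^{-1/2}p_{2t}(x-x')\,n_s(z'-\theta z).
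\end{equation}
For $1\leq p\leq\infty$, with conjugate exponent $p'$, and $j=2,3$,
\begin{equation}\label{E:Kbound}
[K^j_t\nu]_p\leq C\|\nu\|_{L^1(dr)}\,t^{-1/p'}\big(1+(\omega t)^{-1/(2p')}\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $|\nabla p_t|\leq Ct^{-1/2}p_{2t}$ and $|n_{s/2}'|\leq Cs^{-1/2}n_s$. Also $\omega\theta^2/s=\omega/(e^{4\omega t}-1)\leq1/(4t)$. These give \eqref{E:gradkernel}.

By Minkowski's inequality, it suffices to prove \eqref{E:Kbound} for a point mass. The $x$ factor has $L^p$ norm $Ct^{-1/p'}$. If $\theta\geq1/2$, the $z$ factor has $L^p(\R)$ norm at most $Cs^{-1/(2p')}$. If $\theta<1/2$, it is bounded by a constant, and so is its $L^p$ norm on a unit interval. Finally, $1/s\leq C(1+(\omega t)^{-1})$.
\end{proof}

\begin{lemma}\label{L:resolvent}
Let $\cU,\cU'\geq0$ be bounded functions on $\R^{3N}$.
\begin{enumerate}
\item The kernels of $e^{-t(\cL+\cU)}$ and $G_{\cU}$ are nonnegative and decrease as $\cU$ increases. That of $G_{\cU}$ also decreases as $\lambda$ increases. Moreover $\lambda G_01=1$ and $G_{\cU'}-G_{\cU}=G_{\cU'}(\cU-\cU')G_{\cU}$.
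\item For bounded $q$, the function $u=G_{\cU}q$ is the unique bounded solution of $(\lambda+\cL+\cU)u=q$. It lies in $W^{2,p}_{\rm loc}$ for all $p<\infty$, and each $D_ju$ is bounded.
\item Multiplication by such a $u$ preserves the domain of $\cL$ in $L^2(m^N)$, and
\[
\cL(u\Theta)=u\cL\Theta+(\cL u)\Theta-2\sum_jD_ju\cdot D_j\Theta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the Feynman--Kac and Duhamel formulas. In (2), local regularity is standard elliptic theory. Uniqueness follows from the maximum principle, because $\sum_j|r_j|^2+C_{N,\omega}$ is a positive supersolution that tends to infinity. The gradient bound follows from $u=G_0(q-\cU u)$ and \eqref{E:gradkernel}. For (3), the identity holds against test functions in $C_c^\infty$, which is a form core, and its right side is in $L^2(m^N)$.
\end{proof}

\section{Deducing Theorems \ref{T:soft} and \ref{T:GP} from Theorem \ref{T:general}}\label{A:deduce}

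Put $\epsilon=\omega^{-1/2}$, and note that $dm_*=n_1(z)\,dx\,dz$ with $n_1(0)=\int h^4$. Competitors in \eqref{E:cap} may be truncated to take values in $[0,1]$. Hence
\begin{equation}\label{E:mono}
\capa(v)\leq\capa(v+v')\leq\capa(v)+\int v'\,dm_* .
\end{equation}
The same inequalities hold for $8\pi\scat$, with Lebesgue measure in place of $m_*$.

\begin{proof}[Proof of Theorem \ref{T:soft}]
Let $R=a^\beta$ and $\sigma_N=R/\epsilon$. Then $R\to0$, $\sigma_N\to\sigma$, and
\[
v(x,z)=\frac1{NR^2\sigma_N}V\Big(\frac xR,\frac z{\sigma_N}\Big).
\]
Conditions (V2) and (V3) follow from $V\in L^1$. By \eqref{E:mono} and dominated convergence,
\[
N\capa(v)\leq N\int v\,dm_*=\int V(x,z)\,n_1(\sigma_Nz)\,dx\,dz\longrightarrow g .
\]
This proves (V1) when $\sigma=\infty$.

Let $\sigma<\infty$. Then $\log\omega\leq C\log N$, and so $|\log R|\leq C\log N$. For the lower bound we may assume, by monotonicity, that $V$ is bounded and compactly supported. The minimizer $w$ in \eqref{E:cap} satisfies $\capa(v)=\int v(1-w)\,dm_*$ and $0\leq w\leq\int_0^\infty e^{-t}K_t^2v\,dt$. Split this integral at $t=R^2$, and use \eqref{E:Kbound} with $p=\infty$ for $t>R^2$. We get
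\[
\|w\|_\infty\leq R^2\|v\|_\infty+\frac CN\Big(1+|\log R|+\frac\epsilon R\Big)\leq C\Big(a^{1-\beta}+\frac{\log N}N\Big)\longrightarrow0 .
\]
Therefore $N\capa(v)\to g$, and Theorem \ref{T:general} applies.
\end{proof}

For $\beta=1$, the inverse capacity is asymptotically the sum of a two-dimensional part and a three-dimensional part. A corresponding computation for radial potentials appears in \cite{SY}.

\begin{proposition}\label{P:series}
Let $\beta=1$, let $V\neq0$ have compact support, and let $\delta=a/\epsilon$ be bounded. Put $b=8\pi\scat(V)\,n_1(0)\,\delta$. Then, as $\omega\to\infty$,
\[
\capa(v)\Big(\frac{\log\omega}{8\pi}+\frac1b\Big)\longrightarrow1 .
\]
\end{proposition}

\begin{proof}
Note that $0<\scat(V)<\infty$; positivity follows from Sobolev's inequality and Fatou's lemma. Passing to subsequences, we may assume that $\delta\to\delta_0\geq0$. Replacing $x$ by $\epsilon x$ gives
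\[
\capa(v)=\inf_u\int\big(2|\nabla u|^2+\epsilon^2u^2+V_\delta(1-u)^2\big)\,dm_*,\qquad V_\delta=\delta^{-2}V(\cdot/\delta).
\]
Fix $\rho$ such that every $V_\delta$ is supported in the ball $B=\{|r|<\rho\}$, and let $Z=\{|x|<\rho\}$. Let $\bar u$ be the mean of $u$ on $\partial Z$ with respect to the uniform angular measure times $n_1(z)dz$.

\emph{The exterior.} Averaging in the angle and in $z$ lowers the energy outside $Z$. The resulting radial problem is solved by $\bar u\,u_{\rm ext}$, where
\[
u_{\rm ext}=\frac{K_0(\epsilon|x|/\sqrt2)}{K_0(y)},\qquad y=\frac{\epsilon\rho}{\sqrt2},
\]
and $K_0,K_1$ are the modified Bessel functions. So the exterior energy is at least $\bar u^2/\ell$, with equality for multiples of $u_{\rm ext}$, where
\[
\ell=\frac{K_0(y)}{4\pi yK_1(y)}=(1+o(1))\frac{\log\omega}{8\pi}.
\]

\emph{Lower bound.} Define
\[
\iota=\inf_{\bar U=0}\int_Z\big(2|\nabla U|^2+V_\delta(1-U)^2\big)\,dm_* .
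\]
Writing $1-u=(1-\bar u)(1-U)$ when $\bar u\neq1$, we see that the energy in $Z$ is at least $\iota(1-\bar u)^2$. Minimizing over $\bar u$ gives $1/\capa(v)\leq\ell+1/\iota$.

The Poincar\'e and trace inequalities for the product of the disc and the Gaussian line, followed by Sobolev's inequality on $B$, give
\begin{equation}\label{E:Poincare}
\|U\|_{L^6(B)}\leq C\|\nabla U\|_{L^2(Z,m_*)}\qquad\text{whenever }\bar U=0 .
\end{equation}
Suppose $\delta_0>0$. If $\iota\to0$ along a subsequence, then by \eqref{E:Poincare} near-minimizers satisfy $U(\delta\,\cdot)\to0$ in $L^6$ on the support of $V$. Fatou's lemma would force $V=0$. Hence $1/\iota$ is bounded, as is $1/b$, and both are $o(\ell)$.

Suppose $\delta_0=0$, and consider a subsequence on which $\iota/\delta$ is bounded. For near-minimizers $U$, the functions $U(\delta\,\cdot)$ are bounded in $L^6(B/\delta)$, and their gradients are bounded in $L^2(B/\delta)$. A further subsequence converges weakly in $H^1_{\rm loc}$ and almost everywhere to an element of $\dot H^1(\R^3)$. Lower semicontinuity on each fixed ball, where $n_1(\delta z)\to n_1(0)$ uniformly, gives $\liminf\iota/b\geq1$.

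In both cases $1/\capa(v)\leq(1+o(1))(\ell+1/b)$.

\emph{Upper bound.} If $\delta_0>0$, take $u=1$ in $Z$ and $u=u_{\rm ext}$ outside. Then
\[
\capa(v)\leq1/\ell+C\epsilon^2=(1+o(1))/(\ell+1/b).
\]
If $\delta_0=0$, let $\eta>0$. Choose a compactly supported $U_0$ with values in $[0,1]$ and
\[
\int\big(2|\nabla U_0|^2+V(1-U_0)^2\big)\,dr\leq(1+\eta)\,8\pi\scat(V).
\]
For $\tau\in[0,1]$, take $u=\tau+(1-\tau)U_0(\cdot/\delta)$ in $Z$ and $u=\tau u_{\rm ext}$ outside. Since $n_1\leq n_1(0)$, for small $\delta$ the energy of $u$ is at most
\[
\frac{\tau^2}\ell+(1+\eta)b(1-\tau)^2+C\epsilon^2\big(\tau^2+(1-\tau)^2\delta^3\big)\leq(1+\eta+o(1))\Big(\frac{\tau^2}\ell+b(1-\tau)^2\Big).
\]
The minimum of the last bracket over $\tau$ is $(\ell+1/b)^{-1}$. Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:GP}]
In case (i), $v$ is supported where $|x|\leq Ca$ and $|z|\leq C$, and $a\to0$. So (V2) and (V3) hold, and (V1) follows from Proposition \ref{P:series} and \eqref{E:g}.

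In case (ii), let $V_L=V\mathbf 1_{|r|\leq L}$ for large $L$, and let $v_L$ be given by \eqref{E:v} with $V_L$ in place of $V$. Then
\[
N\int(v-v_L)\,dx\,dz=Na\sqrt\omega\int_{|r|>L}V\leq C\int_{|r|>L}V,
\]
which tends to zero as $L\to\infty$, uniformly along the sequence. This gives (V2) and (V3). By \eqref{E:mono}, $N\capa(v)-N\capa(v_L)$ is also uniformly small for large $L$, and $\scat(V_L)\to\scat(V)$. Replacing $V$ by $V_L$ multiplies the left side of \eqref{E:g} by a factor between $\scat(V_L)/\scat(V)$ and $1$. We apply Proposition \ref{P:series} to $V_L$ and then let $L\to\infty$ to obtain (V1).

In both cases Theorem \ref{T:general} applies.
\end{proof}

\end{document}
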